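\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\Po}{\mathrm{P}^{\omega}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\hit}{\mathsf{h}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\diam}{diam}

\title[A discontinuous transition for a biased walk]{A discontinuous phase transition for the biased random walk on the interlacement set}
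\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the biased random walk on the interlacement set of~$\Z^4$ at a large level~$u$. We prove that there is a critical bias and that the walk is ballistic at this bias. Its speed is at least $1-e^{-cu}$ there, and is zero for every larger bias. The jump is caused by a power-law correction to the probability of a deep trap.
\end{abstract}

\maketitle

\section{Introduction}

Random interlacements, defined by Sznitman~\cite{Szn10}, are a Poisson cloud of doubly infinite random walk trajectories in~$\Z^d$, $d\geq3$, with intensity proportional to a parameter $u>0$; see~\cite{DRS} for an introduction. The union of the trajectories is a connected random graph whose correlations decay only like $\|x-y\|^{2-d}$. Fribergh and Popov~\cite{FP} began the study of the biased random walk on this graph. For $d=3$ they proved that it is slower than any power, whatever the bias. For $d\geq4$ they proved that a large bias gives zero speed. They conjectured that a small bias gives positive speed, as it does on Bernoulli percolation clusters, and named the lack of independence as the obstacle to a proof.

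On a Bernoulli cluster, the two regimes were found in~\cite{BGP,Szn03}, and Fribergh and Hammond~\cite{FH} showed that a single critical bias~$\beta_c$ separates them. They conjectured that the speed at~$\beta_c$ is zero, in agreement with the physical prediction~\cite{DS}. This is known for Galton--Watson trees~\cite{LPP} and for a percolation model on the ladder~\cite{LM}. The reason is as follows. A dead end of depth~$n$ holds the walk for a time of order~$\beta^n$ and has probability of order~$\beta_c^{-n}$ (see~\cite{FH26} for such asymptotics in Bernoulli percolation). At $\beta=\beta_c$ all depths therefore contribute equally to the mean delay, which is infinite. On a comb one can avoid this by tuning the law of the teeth~\cite{KB}.

We show that four-dimensional interlacements of high intensity avoid it without any tuning. The walk is ballistic at the critical bias, where it moves at almost the largest possible speed. Any increase of the bias then brings the speed to zero. We know of no earlier example of this behaviour for a percolation model on~$\Z^d$.

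\subsection{The model}

We work in~$\Z^4$. Let $(S_n)$ be simple random walk, with law~$P_x$ and Green function~$g$. For a finite set~$K$, let $e_K(x)=P_x[S_n\notin K\text{ for all }n\geq1]\one\{x\in K\}$ and $\capa(K)=\sum_xe_K(x)$. Under~$\bP$, the interlacement at level~$u$ is a Poisson process of trajectories with intensity~$u\nu$. The measure~$\nu$ is invariant under lattice symmetries and time reversal. It gives mass $e_K(x)$ to the trajectories that first enter~$K$ at~$x$, and these continue from~$x$ as simple random walks, independently of their past. We write~$\I$ for the set of visited (\emph{occupied}) sites and $\V=\Z^4\setminus\I$, so that
\begin{equation}\label{vacant}
\bP[K\subset\V]=e^{-u\capa(K)}.
\end{equation}

Call $x_1=x\cdot e_1$ the \emph{level} of~$x$. Given $\beta>1$, an edge between neighbouring sites $x,y\in\I$ has conductance $\omega(x,y)=\beta^{\max(x_1,y_1)}$, and all other edges have conductance zero. The walk $(X_n)$ jumps from~$x$ to~$y$ with probability $\omega(x,y)/\pi(x)$, where $\pi(x)=\sum_y\omega(x,y)$. Its quenched law is~$\Po_x$, and its annealed law is $\IP[\,\cdot\,]=\bE[\Po_0[\,\cdot\,]\mid 0\in\I]$. This is the model of~\cite{FP}.

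\subsection{Results}

\begin{theorem}\label{t_main}
There are constants $u_0,c>0$ such that for every $u\geq u_0$ there is $\beta_c\in[e^{cu},e^{10u}]$ for which the following hold $\IP$-a.s.
\begin{enumerate}
\item[(i)] If $1<\beta\leq\beta_c$, then $\liminf_n X_n\cdot e_1/n>0$.
\item[(ii)] If $\sqrt{\beta_c}\leq\beta\leq\beta_c$, and in particular if $\beta=\beta_c$, then
\[
\liminf_{n\to\infty}\frac{X_n\cdot e_1}{n}\geq1-e^{-cu}.
\]
\item[(iii)] If $\beta>\beta_c$, then $X_n/n\to0$. Moreover, for every $\eps>0$ we have $X_n\cdot e_1\leq n^{\ln\beta_c/\ln\beta+\eps}$ for all large~$n$.
\end{enumerate}
\end{theorem}

Part~(i) includes the conjecture of~\cite{FP} for $d=4$ and large~$u$. The main point is that (i) and~(ii) hold at~$\beta_c$ itself. This comes from an estimate on traps. Let $H_k=\{x:x_1\geq k\}$. For $n\geq1$, let $\TT_n(x)$ be the event that $x\in\I$ and the component of~$x$ in $\I\cap H_{x_1-n+1}$ is finite. On this event the walk must descend~$n$ levels to escape from~$x$.

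\begin{theorem}\label{t_traps}
For $u\geq u_0$ we have $\lim_n n^{-1}\ln\bP[\TT_n(0)]=-\ln\beta_c$, and
\begin{equation}\label{tail}
\bP[\TT_n(0)]\leq(n+1)^{-cu}\,\beta_c^{-n}\qquad\text{for all }n\geq1.
\end{equation}
\end{theorem}

Here is the origin of the power of~$n$. A trap is a thin tube which the other trajectories avoid, at the cost~\eqref{vacant}. Two tubes of length~$n$ placed end to end shield each other. The capacity of their union is smaller than the sum of their capacities by an amount of order $\sum_{i,j\leq n}(i+j)^{2-d}$, which for $d=4$ is of order~$\ln n$. So a tube of length~$2n$ is more likely than two independent tubes of length~$n$, by a factor~$n^{cu}$. This forces the probability of a tube to lie below its exponential rate by a power of~$n$. Inverse-square interactions on a line are also responsible for the discontinuity in the long-range Ising chain~\cite{ACCN}.

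The exponent in~\eqref{tail} grows with~$u$, so we can afford polynomial losses with fixed exponents. This lets us control the walk without a regeneration structure.

\begin{remark}
We do not prove that $X_n/n$ converges when $\beta\leq\beta_c$. By~(ii), all its limit points at~$\beta_c$ are within $e^{-cu}$ of~$e_1$ in each coordinate. We also do not treat small~$u$ or $d\geq5$. For $d\geq5$ the sum above is bounded, and we expect the speed at the critical bias to be zero.
\end{remark}

Several tools come from earlier work. The description of~$\beta_c$ by a trap exponent, and the idea of watching the walk outside traps in Lemma~\ref{l_exit}, are from~\cite{FH}. Creating a trap by inserting a loop is from~\cite{FP}. Lemma~\ref{l_skel} is a version of the binary coarse-graining in~\cite{PT,GRS}. The conditioning on excursions in Section~\ref{s_find} follows the approach of~\cite{AP}.

\section{Preliminary estimates}

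Distances are taken in the sup norm $\|\cdot\|$, and $B(x,r)$ is the closed ball. A set is $*$-connected if it is connected through steps of norm one. We write $\bar K$ for the union of~$K$ and its neighbours. A path~$\gamma$ has $|\gamma|$ steps, and we also write~$\gamma$ for its range. The constants $c,C>0$ are absolute unless they carry subscripts naming parameters; they may change from line to line. We always assume that $u\geq u_0$, with~$u_0$ a large absolute constant.

We use the standard facts $g(x,y)\asymp(1+\|x-y\|)^{-2}$ and $\capa(B(0,r))\asymp r^2$, the Harnack inequality and the gradient estimate for harmonic functions~\cite[Chapter~6]{LL}, and electrical network theory~\cite[Chapter~2]{LP}.

\subsection{Connectedness and exit probabilities}

For finite sets $K$ and~$P$, put
\begin{gather*}
\hit_K(x)=P_x[S_n\in K\text{ for some }n\geq0]=\sum_yg(x,y)e_K(y),\\
\Gamma(P)=\max_{x\in P}\sum_{y\in P}g(x,y).
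\end{gather*}

\begin{lemma}\label{l_cap}
\begin{enumerate}
\item[(a)] $\capa(P)\geq|P|/\Gamma(P)$, and $\hit_P(x)\geq\Gamma(P)^{-1}\sum_{y\in P}g(x,y)$.
\item[(b)] If $\hit_K\leq1/4$ on~$P$, then $\capa(K\cup P)\geq\capa(K)+\frac12\capa(P)$.
\item[(c)] Let $K\ni z$ and $K'\ni z+e_1$ be connected, and suppose that they reach distance $n-1$ from~$z$ and from $z+e_1$ respectively. Then
\[
\capa(K\cup K')\leq\capa(K)+\capa(K')-c\ln n.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For~(a), sum the identity $\hit_P=1$ over~$P$, and note that the mean time spent in~$P$ is at most $\hit_P(x)\Gamma(P)$.

The quantity $\capa(K)+\capa(P)-\capa(K\cup P)$ is the $\nu$-mass of the trajectories that visit both sets. Such a trajectory visits~$K$ after its first visit to~$P$ or before its last one. By time reversal this mass is at most $2\sum_xe_P(x)\hit_K(x)$, which gives~(b).

For~(c), choose $P\subset K$ with one site at each distance $0,\dots,n-1$ from~$z$, and choose $P'\subset K'$ likewise around $z+e_1$. Then $\Gamma(P),\Gamma(P')\leq C$. By~(a), the mass of the trajectories that visit both sets is at least
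\[
\sum_xe_P(x)\hit_{P'}(x)\geq c\sum_{y\in P'}\hit_P(y)\geq c\sum_{0\leq i,j<n}(i+j+2)^{-2}\geq c\ln n.\qedhere
\]
\end{proof}

\begin{lemma}\label{l_skel}
For every $s\geq1$ there is a family of at most $e^{Cs}$ sets containing the origin, called \emph{$s$-skeletons}, with the following properties. Each of them satisfies $cs\leq|P|\leq2s$ and $\Gamma(P)\leq C$. Every $*$-connected set of diameter at least~$s$ contains a translate of one of them.
\end{lemma}

\begin{proof}
Let $L_0=0$ and $L_{m+1}=2L_m+\lceil2^{2m/3}\rceil$, so that $2^m-1\leq L_m\leq C2^m$. Let $\mathcal S_0=\{\{0\}\}$. Let $\mathcal S_{m+1}$ consist of the sets $P\cup(P'+v)$ with $P,P'\in\mathcal S_m$ and $\|v\|\leq L_{m+1}$ whose two parts are at distance at least $2^{2m/3}$. Then $\ln|\mathcal S_{m+1}|\leq2\ln|\mathcal S_m|+C(m+1)$, so $|\mathcal S_m|\leq e^{C2^m}$. Each $P\in\mathcal S_m$ has $2^m$ sites, and $\Gamma(P)\leq C+C\sum_i2^i2^{-4i/3}\leq C$.

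A $*$-path of diameter at least $L_{m+1}$ has a subpath of diameter $L_{m+1}$ whose endpoints are at distance $L_{m+1}$. The initial and final pieces of diameter~$L_m$ of this subpath are at distance at least $2^{2m/3}$. By induction, every $*$-path of diameter at least~$L_m$ contains a translate of a member of~$\mathcal S_m$. Take the largest~$m$ with $L_m\leq s$.
\end{proof}

In particular, $\capa(K)\geq c\diam K$ for connected~$K$. By~\eqref{vacant} and a union bound, for $L,s\geq1$,
\begin{equation}\label{arm}
\bP[\V\cap B(x,L)\text{ contains a $*$-connected set of diameter}\geq s]\leq CL^4e^{-cus}.
\end{equation}

We also use a result of Tim\'ar~\cite[Lemma~2]{Tim}. Let~$K$ be a finite connected subset of a box or a half-space~$Q$. Then the neighbours of~$K$ in $Q\setminus K$ that are joined within $Q\setminus K$ to a given site, or to infinity, form a $*$-connected set.

For a finite connected $D\subset H_0$, let $S(D)$ be this set for $Q=H_0$, as seen from infinity. We call it the \emph{shell} of~$D$. Every ray from a site of~$D$ in one of the directions $e_1,\pm e_2,\pm e_3,\pm e_4$ meets $S(D)$, so $\diam S(D)\geq\diam D$. If~$D$ is a component of $\I\cap H_0$, then $S(D)$ is vacant. Summing~\eqref{arm} over the possible diameters, we get for $t\geq1$
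\begin{equation}\label{diam}
\bP[\text{the component of $x$ in $\I\cap H_0$ is finite and has diameter}\geq t]\leq e^{-cut}.
\end{equation}

We turn to the walk. Let $1<\beta\leq e^{10u}$, and set
\[
\theta=\lceil u+1/\ln\beta\rceil .
\]
For an integer $r\geq\theta^4$ we then have $r^{-1/4}\leq\ln\beta\leq r$. Define
\[
\Lambda(x,r)=\{y:|y_1-x_1|<r,\ \|y-x\|<r^{12}\}.
\]
Let $\RR(x,r)$ be the event that $\V\cap B(x,2r^{12})$ contains a $*$-connected set of diameter at least $r/10$. By~\eqref{arm}, $\bP[\RR(x,r)]\leq e^{-r}$. Let $\TT_n^r(y)$ be the event that $\TT_n(y)$ occurs with a component of diameter less than $r/10$.

\begin{lemma}\label{l_exit}
Let $r\geq\theta^4$ and $\Lambda=\Lambda(x,r)$. Suppose that $x\in\I$ and that $\RR(x,r)$ does not occur.
\begin{enumerate}
\item[(a)] With $\Po_x$-probability at least $1-e^{-\sqrt r}$, the walk leaves~$\Lambda$ at level $x_1+r$.
\item[(b)] If $\TT_n^r(y)$ occurs for no $y\in\Lambda$, then the mean exit time from~$\Lambda$ is at most $Cr^{41}\beta^{n-1}$, from any starting site.
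\end{enumerate}
\end{lemma}

\begin{proof}
Let $y\in\I\cap\Lambda$ and $0\leq h\leq r$. Let~$K$ be the component of~$y$ in $\I\cap Q$, where $Q=B(y,3r)\cap H_{y_1-h}$. Suppose that~$K$ misses the top face of~$Q$. Its boundary seen from that face is vacant and $*$-connected, so it has diameter less than $r/10$. Vertical rays show that the horizontal extent of~$K$ is less than $r/10$. Hence~$K$ misses the sides of~$Q$, and horizontal rays bound its vertical extent in the same way. So $\diam K<r/10$, and~$K$ is a whole component of $\I\cap H_{y_1-h}$. Since~$\I$ has no finite components, this forces $h<r/10$.

Let $b(y)$ be the least~$h$ for which~$K$ meets the top face of~$Q$. We have shown that $b(y)\leq r/10+1$, and that $b(y)\geq n$ implies $\TT_n^r(y)$. A simple path to the top face leaves~$\Lambda$ and has at most $Cr^4$ edges. So the effective resistance from~$y$ to~$\Lambda^c$ is at most $Cr^4\beta^{b(y)-y_1}$.

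Let~$G$ be the Green function of the walk killed on leaving~$\Lambda$, and let $b^*=\max_{\I\cap\Lambda}b$. Then
\begin{equation}\label{green}
G(y,z)\leq G(z,z)\leq Cr^4\beta^{b^*}.
\end{equation}
Indeed, $G(z,z)$ is $\pi(z)$ times the resistance from~$z$ to~$\Lambda^c$. If $z+e_1$ is vacant, then $\pi(z)\leq8\beta^{z_1}$. Otherwise $\pi(z)\leq8\beta^{z_1+1}$, and we bound the resistance by a path through $z+e_1$. As $|\Lambda|\leq Cr^{37}$, part~(b) follows.

By reversibility, $G(x,z)\leq G(x,x)\pi(z)/\pi(x)$. Summing over the sites~$z$ of the lowest level of~$\Lambda$, we see that the walk leaves through the bottom with probability at most $Cr^{40}\beta^{2-r}\beta^{r/10+1}\leq\frac12e^{-\sqrt r}$.

It remains to consider the sides. Call $y\in\I\cap\Lambda$ \emph{free} if $b(y)=0$ and \emph{blocked} otherwise. Thus~$y$ is blocked exactly when its component in $\I\cap H_{y_1}$ has diameter less than $r/10$. A path of blocked sites lies in the component attached in this way to its lowest site. Also, the only neighbour of a free site~$y$ that can be blocked is $y+e_1$. Call an edge free if both its ends are free. It follows that a path in $\I\cap\Lambda$ using no free edge has diameter at most $r/10+2$.

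Divide each free edge into two edges of twice its conductance. Up to repetitions, this does not change the sequence of original sites visited. From the midpoint~$v$ of a free edge, there is a path to~$\Lambda^c$ through the higher end of that edge. It lies within distance $3r+1$ of~$v$, and has at most $Cr^4$ edges, all of conductance at least $\pi(v)/4$. By Cauchy--Schwarz along these paths, every~$f$ that vanishes outside~$\Lambda$ satisfies
\[
\sum_v\pi(v)f(v)^2\leq Cr^8\,\mathcal E(f),
\]
where~$\mathcal E$ is the Dirichlet form. Hence the killed walk, watched only on the midpoints, is a reversible chain with spectral radius at most $1-cr^{-8}$. The probability that it makes more than $r^{11}$ visits is at most
\[
\max_v\Big(\frac{\sum_{v'}\pi(v')}{\pi(v)}\Big)^{1/2}(1-cr^{-8})^{r^{11}}\leq Cr^{19}\beta^{r}e^{-cr^3}\leq\tfrac12e^{-\sqrt r}.
\]
Otherwise the walk moves a distance at most $(r^{11}+2)(r/10+3)<r^{12}$, and cannot leave through a side.
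\end{proof}

\subsection{Traps}

Give a finite nearest-neighbour path the weight
\[
w(\gamma)=8^{-|\gamma|}e^{-u\capa(\bar\gamma)}.
\]
For sites $a,b$ of level~$0$, let $W_n(a,b)$ be the total weight of the paths from~$a$ to~$b$ whose set of levels is exactly $\{0,\dots,n-1\}$. Put $Z_n=8^{-2}W_n(0,0)$.

\begin{lemma}\label{l_loops}
The limit $\zeta=-\lim_nn^{-1}\ln Z_n$ exists, and $cu\leq\zeta\leq10u$. For all $n,a,b$,
\[
Z_n\leq n^{-cu}e^{-\zeta n}\qquad\text{and}\qquad W_n(a,b)\leq64\,n^{-cu}e^{-\zeta n}.
\]
\end{lemma}

We define $\beta_c=e^{\zeta}$.

\begin{proof}
Take loops $\gamma$ and~$\gamma'$ counted by $Z_n$ and~$Z_{n'}$. At the first visit of~$\gamma$ to its top level, insert a step up, a translate of~$\gamma'$, and a step down. This is an injection into the loops counted by $Z_{n+n'}$. Subadditivity of capacity and Lemma~\ref{l_cap}(c) give
\[
Z_{n+n'}\geq Z_nZ_{n'}\qquad\text{and}\qquad Z_{2n}\geq n^{cu}Z_n^2 .
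\]
By the first inequality, $\zeta$ exists and $Z_n\leq e^{-\zeta n}$. By the second, $n^{cu}Z_n^2\leq e^{-2\zeta n}$.

The straight loop gives $Z_n\geq8^{-2n}e^{-9un}$. The sum of $8^{-|\gamma|}$ over all loops at~$0$ is $g(0,0)$, so $Z_n\leq g(0,0)e^{-cu(n-1)}$. These two bounds give the range of~$\zeta$.

Finally, take $\gamma$ and~$\gamma'$ counted by $W_n(a,b)$. Reflect~$\gamma'$ in the plane $\{x_1=-1/2\}$, reverse it, and join it to~$\gamma$ by two vertical steps. Root the resulting loop at a lowest site and translate that site to the origin. The loop crosses between its two middle levels exactly twice, so it determines $\gamma$ and~$\gamma'$. Hence $8^{-4}W_n(a,b)^2\leq Z_{2n}$.
\end{proof}

A general trap is not a single path, since many trajectories may enter it through a wide base. The next lemma, which is deterministic, finds a level~$j$ at which the trap is narrow. It also finds a part of the shell below that level whose capacity more than pays for the~$j$ levels that are discarded.

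\begin{lemma}\label{l_cut}
Let $L\geq2$. For each $j\geq0$ there is a family $\mathfrak P_j$ of at most $L^Ce^{Cj}$ sets, each of capacity at least $80j$, such that the following holds. For every connected $D\subset H_0\cap B(0,L)$ there are $j\geq0$ and $P\in\mathfrak P_j$ with $P\subset S(D)$ for which
\begin{enumerate}
\item[(a)] $D$ has at most~$C$ sites at level~$j$;
\item[(b)] $\hit_{\overline{D\cap H_j}}\leq1/4$ on~$P$.
\end{enumerate}
\end{lemma}

\begin{proof}
We will fix a large multiple~$M$ of~$5^4$, and then a large integer~$m_0$; both are absolute. For $m\geq m_0$, an \emph{$m$-interval} is an interval of levels $[i8^m,(i+1)8^m)$ with $i\geq0$. An \emph{$m$-cube} is a translate of $[0,4^m)^4$ by a vector of $4^m\Z^4$. For an $m$-interval~$I$, let $I^+$ be the concentric interval of triple length. Let $\BB(I)$ be the set of $m$-cubes that meet $S=S(D)$ and have their levels in~$I$. Call~$I$ \emph{wide} if $|\BB(I)|\geq M2^m$.

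There are finitely many wide intervals. Let~$j$ be the least non-negative integer that lies in~$I^+$ for no wide~$I$. Choices of intervals and cubes below are made by fixed rules.

\emph{Step 1: the set~$P$.} Consider the wide intervals that are maximal for inclusion and whose triples meet $[0,j)$. These triples cover $[0,j)$ and lie below~$j$. By Vitali's covering lemma, we can select among these intervals a family with disjoint triples and total length at least $j/9$.

In each selected $m$-interval~$I$, choose $M2^m/5^4$ cubes of $\BB(I)$ at mutual distance at least $4\cdot4^m$. Since~$S$ is $*$-connected, it contains a translate of a $4^m$-skeleton within distance~$4^m$ of each chosen cube. Let~$P$ be the union of all these skeletons. Then $|P|\geq cMj$. The sites coming from~$I$ are at distance at least $|I|/2$ from the levels outside~$I^+$. In particular,~$P$ lies at least $8^{m_0}/2$ levels below~$j$.

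Let $x\in P$ come from an $m$-interval~$I$. We split $\sum_{y\in P}g(x,y)$ into three parts. The skeleton of~$x$ contributes at most~$C$. The other skeletons of~$I$ contribute at most $CM8^m16^{-m}$. Any other selected interval~$I'$ carries at most $CM|I'|$ sites, and $x_1\notin(I')^+$. These intervals therefore contribute at most $CM\sum_{t\geq8^{m_0}}t^{-2}$ in total. So if $2^{m_0}\geq M$, then $\Gamma(P)$ is bounded independently of $M$ and~$m_0$. By Lemma~\ref{l_cap}(a) we can now fix~$M$ so that $\capa(P)\geq80j$.

\emph{Step 2: properties (a) and (b).} For each $m\geq m_0$, neither the $m$-interval containing~$j$ nor the next one is wide. Consider a horizontal layer of $m$-cubes, of which~$N$ meet~$S$. Every row of the layer that meets~$D$ also meets~$S$. So the three coordinate projections of the set of cubes meeting~$D$ have size at most~$N$. By the Loomis--Whitney inequality, at most $N^{3/2}$ cubes of the layer meet~$D$. Summing over layers, the part of~$D$ with levels in $[j,j+8^m]$ meets at most $(2M2^m)^{3/2}$ $m$-cubes. For $m=m_0$ this gives~(a).

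Split $D\cap H_j$ at the levels $j+8^m$, $m\geq m_0$. The part just below level $j+8^m$ is at distance at least $c8^m$ from~$P$, and each $m$-cube has capacity at most $C16^m$. Hence, on~$P$,
\[
\hit_{\overline{D\cap H_j}}\leq C\sum_{m\geq m_0}(M2^m)^{3/2}\,16^m\,64^{-m}\leq CM^{3/2}2^{-m_0/2}.
\]
We fix~$m_0$ so that this is at most~$1/4$. From now on~$C$ may depend on $M$ and~$m_0$.

\emph{Step 3: counting.} Let $\mathfrak P_j$ consist of all the sets~$P$ that can arise with the given value of~$j$. Let $k\geq m_0$ be the least integer with $8^k>j$, so that $8^k\leq C(j+1)$. The intervals $I_0=[0,8^k)$ and $[0,8^{k+1})$ contain~$j$, so they are not wide.

Take a maximal set of sites of $S\cap\{x_1<8^k\}$ at mutual distance more than $3\cdot8^k$. If there are at least two, follow~$S$ from each of them up to distance~$8^k$. These paths stay below level $8^{k+1}$. Each meets at least $2^k/4$ of the $(k+1)$-cubes, and no such cube meets two of them. So there are at most $8M$ sites in the set. They can be chosen in at most $L^C$ ways. Given them, $\BB(I_0)$ consists of fewer than $M2^k$ cubes out of at most $C16^k$, which leaves at most $e^{C8^k}$ possibilities.

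Now descend through the subintervals of~$I_0$, stopping at wide ones. If the parent~$J$ of an $m$-interval~$I$ is not wide, then $\BB(I)$ is a subset of the at most $4^4M2^{m+1}$ subcubes of the members of $\BB(J)$. The number of possible outcomes of the descent is thus at most
\[
\exp\Big(C\sum_{m<k}8^{k-m}2^m\Big)\leq e^{C8^k}.
\]
The outcome determines the selected intervals and the chosen cubes. Given an $m$-cube, there are at most $e^{C4^m}$ choices for its skeleton, including the position. This gives a last factor~$e^{Cj}$, since the selected intervals have total length at most~$j$.
\end{proof}

\subsection{Finding traps in the interlacement set}\label{s_find}

Let $V\subset U$ be boxes. An \emph{excursion} of a trajectory runs from an entrance into~$V$ until the next exit from~$U$. Let $(a_i,b_i)$ be the endpoints of all the excursions. Let~$\GG$ be the $\sigma$-field generated by the trajectories with the interiors of their excursions erased. Then $\I\setminus U$ is $\GG$-measurable. By the strong Markov property, given~$\GG$ the excursions are independent, and the $i$-th one is a simple random walk from~$a_i$ conditioned to leave~$U$ at~$b_i$.

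Suppose that a walk started outside~$U$ avoids~$V$ with probability at least $\kappa>0$. Let $\Sigma=\sum_i\rho(a_i,b_i)$, where $0\leq\rho\leq\bar\rho$. The number of excursions of a trajectory has a geometric tail. The exponential formula for Poisson processes therefore gives $\ln\bE e^{s(\Sigma-\bE\Sigma)}\leq C_\kappa u\capa(V)s^2\bar\rho^2$ for $|s|\bar\rho\leq c_\kappa$. Hence
\begin{equation}\label{bern}
\bP[|\Sigma-\bE\Sigma|>t]\leq2\exp\Big(-c_\kappa\min\Big\{\frac{t^2}{u\capa(V)\bar\rho^2},\frac t{\bar\rho}\Big\}\Big).
\end{equation}

Call an event \emph{$r$-local} if it is determined by the multiset of the maximal pieces of trajectories inside $B(0,r)$. We write $E(x)$ for the translate of an event~$E$ by~$x$. The first lemma bounds the conditional probability of a rare local event, which need not be monotone.

\begin{lemma}\label{l_dec}
Let $r\geq u$ be an integer and let $R=r^{12}$. There is a $3R$-local event~$\NN_r$ with $\bP[\NN_r]\leq e^{-R}$ such that, for every $r$-local event~$E$ and every non-negative function~$\phi$ of $\I\setminus B(0,2R)$,
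\[
\bE[\phi\,\one_{E\setminus\NN_r}]\leq(C\bP[E]+e^{-r})\,\bE[\phi].
\]
\end{lemma}

\begin{proof}
Let $A=B(0,r)$, $V=B(0,R)$ and $U=B(0,2R)$. The \emph{trace} of a trajectory or an excursion is its part between the first and last visits to~$A$. The event~$E$ is a function of the multiset of traces, and this function is the same for trajectories and for excursions. A trace~$\sigma$ from~$y$ to~$z$ has $\nu$-mass $\nu(\sigma)=e_A(y)8^{-|\sigma|}e_A(z)$.

Let~$\tau$ be the exit time from~$U$, let~$H$ be the first positive time in~$A$, and let~$g_U$ be the Green function killed at~$\tau$. For a function~$f$ and $y\in A$, put
\[
Jf(y)=f(y)-E_y[f(S_H);H<\tau].
\]
Fix endpoints $a,b$, and set $f_a=g_U(\cdot,a)$ and $\psi_b=P_\cdot[S_\tau=b]$. By path reversal and the Markov property,
\[
Jf_a(y)=P_a[H<\tau,\ S_H=y],\qquad J\psi_b(z)=P_z[\tau<H,\ S_\tau=b].
\]
So an excursion from~$a$ to~$b$ has a given trace $\sigma\subset U$ with probability
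\[
p_{a,b}(\sigma)=Jf_a(y)\,8^{-|\sigma|}\,J\psi_b(z)/\psi_b(a).
\]
Both $f_a$ and~$\psi_b$ are positive and harmonic in $B(0,R-1)$. On~$A$ they therefore equal their values at~$0$ up to a factor $1+O(r/R)$. Also $P_y[\tau<H]=e_A(y)+O(r^2/R^2)$, and $e_A(y)\geq c/r$ on the inner boundary of~$A$ by gambler's ruin. It follows that
\[
p_{a,b}(\sigma)=\rho(a,b)\,\nu(\sigma)\,(1+O(r^{-10})),\qquad
\rho(a,b):=\frac{f_a(0)\psi_b(0)}{\psi_b(a)}\leq CR^{-2}.
\]
A walk started outside~$U$ visits~$A$ with probability $O(r^2/R^2)$. This has two consequences. First, the excursion visits~$A$ with probability $p_{a,b}=\rho(a,b)\capa(A)(1+O(r^{-10}))$. Second, the mean number of excursions that visit~$A$ is $u\capa(A)(1+O(r^{-10}))$. Hence $\Sigma=\sum_i\rho(a_i,b_i)$ has mean $u(1+O(r^{-10}))$.

Let $\NN_r=\{|\Sigma-\bE\Sigma|>r^{-4}\}$. This event is $3R$-local and $\GG$-measurable, and~\eqref{bern} bounds its probability by $2e^{-cr^{15}}\leq e^{-R}$. Outside it, writing $p_i=p_{a_i,b_i}$, we have
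\[
\sum_ip_i(\sigma)\leq(1+Cr^{-4})u\nu(\sigma),\qquad\sum_ip_i\geq u\capa(A)-Cr^{-2},\qquad\max_ip_i\leq r^{-4}.
\]
Thus the conditional probability, given~$\GG$, of any multiset of~$n$ traces is at most $2e^{Cn/r^4}$ times its probability under the Poisson process with intensity~$u\nu$. The number~$N$ of points of that process is Poisson with mean at most~$Cr^3$. So, outside~$\NN_r$,
\[
\bP[E\mid\GG]\leq C\bP[E]+2\bE[e^{CN/r^4};N>r^4]\leq C\bP[E]+e^{-r}.\qedhere
\]
\end{proof}

The second lemma creates a trap at the correct exponential cost. Fix $\eps\in(0,1)$. For a large integer~$h$, let $\ell=\lceil\eps h\rceil$ and $y=x+\ell e_1$. Let $\DD(x)$ be the event that
\begin{itemize}
\item the segment from~$x$ to~$y$ is occupied;
\item the component of~$y$ in $\I\cap H_{y_1}$ has top level $y_1+h$ and diameter at most~$Ch$;
\item this component is joined to the rest of~$\I$ only by the edge $\{y-e_1,y\}$.
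\end{itemize}

\begin{lemma}\label{l_dig}
Let~$h$ be large, depending on $u$ and~$\eps$. Let~$\phi$ be a function of $\I\cap\{z_1\leq x_1\}$ with values in $[0,1]$, which vanishes when $x\notin\I$. Then
\[
\bE[\phi\,\one_{\DD(x)}]\geq e^{-(\zeta+7\eps)h}\big(\bE[\phi]-e^{-c_{u,\eps}h^2}\big).
\]
\end{lemma}

\begin{proof}
Let $\mathcal L$ be the set of loops counted by $Z_{h+1}$ for which $\capa(\bar\gamma)\leq11h$. They have diameter at most~$Ch$. The other loops have total weight at most $g(0,0)e^{-11uh}$, so $\sum_{\gamma\in\mathcal L}w(\gamma)\geq e^{-(\zeta+\eps)h}$.

For $\gamma\in\mathcal L$, let $\lambda_\gamma$ go straight from~$x$ to~$y$, follow $y+\gamma$, and go straight back to~$x$. On $\{x\in\I\}$, choose a trajectory through~$x$ uniformly at random. After its first visit to~$x$ it follows~$\lambda_\gamma$ with probability $8^{-2\ell-|\gamma|}$. These events are disjoint for different~$\gamma$, since $\lambda_\gamma$ returns to~$x$ only at its end. Given one of them, erasing~$\lambda_\gamma$ does not change~$\phi$, and leaves a configuration with the law $\bP[\,\cdot\mid x\in\I]$. If $y+\bar\gamma$ is vacant in that configuration, then $\DD(x)$ occurs in the original one. Therefore
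\begin{equation}\label{insert}
\bE[\phi\,\one_{\DD(x)}]\geq8^{-2\ell}\sum_{\gamma\in\mathcal L}8^{-|\gamma|}\,\bE[\phi\,\one\{y+\bar\gamma\subset\V\}].
\end{equation}

Fix~$\gamma$ and put $A=y+\bar\gamma$. Then~$A$ lies in the box $B(x,Ch)\cap H_{y_1-1}$. Let $V$ and~$U$ be the neighbourhoods of this box of radii $\ell/4$ and $\ell/2$, so that~$\phi$ is $\GG$-measurable. A walk started on the boundary of~$V$, or outside~$V$, visits~$A$ with probability at most $C\capa(A)\ell^{-2}\leq C_\eps/h$. By the Harnack inequality, the conditional probability~$p_i$ that the $i$-th excursion visits~$A$ is also at most $C_\eps/h$. The mean of $\sum_ip_i$ is the mean number of excursions visiting~$A$, which is at most $u\capa(A)(1+C_\eps/h)$. Apply~\eqref{bern} with $t=\eps h/2$. Outside an event of probability $e^{-c_{u,\eps}h^2}$, we get
\[
\bP[A\subset\V\mid\GG]=\prod_i(1-p_i)\geq\exp\Big(-\Big(1+\frac{C_\eps}h\Big)\sum_ip_i\Big)\geq e^{-u\capa(A)-\eps h}.
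\]
Substituting this in~\eqref{insert} proves the lemma, because $2\ln8<5$.
\end{proof}

\section{Proofs of the main theorems}

\subsection{The depth of traps}

We prove Theorem~\ref{t_traps}. Lemma~\ref{l_dig} with $\phi=\one\{x\in\I\}$ shows that, with probability at least $\frac14e^{-(\zeta+7\eps)h}$, the event $\TT_{h+1}(z)$ occurs for some $z\in B(x,Ch)$. Hence $\liminf n^{-1}\ln\bP[\TT_n(0)]\geq-\zeta$, and it remains to prove~\eqref{tail}.

Let $x=(n-1)e_1$ and $q_n=\bP[\TT_n(x)]$. On $\TT_n(x)$, let~$D$ be the finite component of~$x$ in $\I\cap H_0$.

\emph{Deep traps.} Let $n\geq2$. By~\eqref{diam}, $D\subset B(0,Cn)$ outside an event of probability $e^{-2\zeta n}$. Take $j$ and~$P$ from Lemma~\ref{l_cut} with $L=Cn$; the set~$P$ is vacant. Since $cu\leq\zeta\leq10u$ and~$u$ is large,
\begin{equation}\label{sumP}
\sum_{P\in\mathfrak P_j}e^{-u\capa(P)/2}\leq n^Ce^{Cj-40uj}\leq n^Ce^{-3\zeta j}.
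\end{equation}
By~\eqref{vacant}, the case $j\geq n$ therefore has probability at most $n^Ce^{-2\zeta n}$.

Suppose that $j<n$, and let~$F$ be the set of sites of~$D$ at level~$j$. It has at most~$C$ elements, so there are at most $n^C$ possibilities for it. Take a trajectory through~$x$, and let~$\gamma$ be a maximal piece of it in~$H_j$ that contains~$x$. Then $\gamma\subset D\cap H_j$. Its endpoints are in~$F$, it spans at least $n-j$ levels, and $\hit_{\bar\gamma}\leq1/4$ on~$P$.

A trajectory that visits $\bar\gamma\cap H_j$ is inside $D\cap H_j$ at that time, and can leave this finite set only through~$F$. The rest of~$\bar\gamma$ is contained in~$\bar F$. So every trajectory that visits $\bar\gamma\cup P$ also visits~$\bar F$. For fixed $\gamma$, $P$ and~$F$, Lemma~\ref{l_cap}(b) bounds the probability of this by
\[
\exp\big(-u\capa(\bar\gamma\cup P)+u\capa(\bar F)\big)\leq e^{Cu}\,e^{-u\capa(\bar\gamma)}\,e^{-u\capa(P)/2}.
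\]
The trajectories that contain~$\gamma$ as a subpath have $\nu$-mass at most $8^{-|\gamma|}$, because the number of visits to a site has $\nu$-integral one. Apply the Mecke formula to the trajectory containing~$\gamma$, and sum over $\gamma$, $F$, $P$ and~$j$. By~\eqref{sumP} and Lemma~\ref{l_loops}, the case $j<n$ has probability at most
\[
e^{Cu}n^C\sum_{j<n}e^{-3\zeta j}\sum_{m\geq n-j}\max_{a,b}W_m(a,b)
\leq e^{Cu}n^Ce^{-\zeta n}\sum_{j<n}e^{-2\zeta j}(n-j)^{-cu}.
\]
We have $n\leq(j+1)(n-j)$, and $(j+1)^{cu}\leq e^{\zeta j}$ if~$c$ is small enough. Altogether,
\[
q_n\leq e^{Cu}n^{C-cu}e^{-\zeta n}.
\]
This gives~\eqref{tail}, with a smaller~$c$, for all~$n$ larger than an absolute constant~$n_0$.

\emph{Shallow traps.} For $n\leq n_0$ it suffices to show that $q_n\leq Ce^{-cu}e^{-\zeta n}$. By~\eqref{diam} we may assume that~$D$ belongs to a fixed finite family of sets. The set~$D$ reaches level~$0$, since~$\I$ has no finite components. Its levels are thus $0,\dots,m-1$ for some $m\geq n$. The set $\partial D$ of its neighbours in $H_0\setminus D$ is vacant.

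Let~$D^*$ be the union of~$D$ and its mirror image in $\{x_1=-1/2\}$. The outer boundary of~$D^*$ consists of~$\partial D$ and its mirror image. The trajectories that visit both have mass at least~$c$, so $\capa(\overline{D^*})\leq2\capa(\partial D)-c$. Also,~$D^*$ contains a loop of bounded length from its bottom to its top. Therefore
\[
c\,e^{cu}\,e^{-2u\capa(\partial D)}\leq Z_{2m}\leq e^{-2\zeta n}.
\]
So $\bP[\partial D\subset\V]\leq Ce^{-cu}e^{-\zeta n}$, and we sum over the finite family. \qed

\subsection{The walk is ballistic up to and at the critical bias}

Let $1<\beta\leq\beta_c$. Let~$T_k$ be the hitting time of level~$k$ by~$X$. It is a.s.\ finite for $k\geq0$, by Lemma~\ref{l_exit}(a) with $x=0$ and $r\to\infty$. Put $\xi_k=X_{T_k}$, and let $\FF_k$ be generated by the path of~$X$ up to time~$T_k$. We first show that the walk can increase its chance of meeting a local event by at most a polynomial factor.

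\begin{lemma}\label{l_sample}
Let $r\geq\theta^4$ be an integer, let~$E$ be $r$-local, and put $p=r^C\bP[E]+e^{-r/2}$. Then $\IP[E(\xi_k)]\leq p$ for all $k\geq0$. Moreover, if $k\geq\Delta\geq3r^{12}$ and $F\in\FF_{k-\Delta}$, then
\[
\IP[F\cap E(\xi_k)]\leq p\,\IP[F]+e^{-\Delta^c}.
\]
\end{lemma}

\begin{proof}
Let $s=3r^{12}$, and define
\[
E'=\RR(0,s)\cup\bigcup_{\|x\|\leq s^{12}}\NN_r(x).
\]
This event is $r^{150}$-local, and $\bP[E']\leq e^{-r^{11}}$. We claim that, for $k\geq s$ and $F\in\FF_{k-s}$,
\begin{equation}\label{step}
\IP[F\cap E(\xi_k)]\leq\IP[F\cap E'(\xi_{k-s})]+r^C(\bP[E]+e^{-r})\,\IP[F].
\end{equation}
Indeed, suppose that $\xi_{k-s}=y$ and that $E'(y)$ fails. By Lemma~\ref{l_exit}(a), $\|\xi_k-y\|\leq s^{12}$ except with quenched probability $e^{-\sqrt s}\leq e^{-r}$. In that case $E(\xi_k)$ implies $E(x)\setminus\NN_r(x)$ for one of at most $r^C$ sites~$x$ of level~$k$ near~$y$. The function
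\[
\phi_y=\one\{0\in\I\}\,\Po_0[F,\ \xi_{k-s}=y]
\]
depends only on the levels up to $k-s$, and these do not meet $B(x,2r^{12})$. Apply Lemma~\ref{l_dec} to~$\phi_y$ for each such~$x$, and sum over~$y$. This proves~\eqref{step}.

If $k<s$, we use instead Lemma~\ref{l_exit}(a) at the origin and a union bound over $B(0,s^{12})$. Since $\bP[0\in\I]\geq1/2$, this gives
\begin{equation}\label{last}
\IP[E(\xi_k)]\leq r^C(\bP[E]+e^{-r}).
\end{equation}

Now iterate, with $r_0=r$, $r_{i+1}=r_i^{150}$, $s_i=3r_i^{12}$, $E_0=E$ and $E_{i+1}=E_i'$. For $i\geq1$ we have $r_i^C(\bP[E_i]+e^{-r_i})\leq e^{-r_{i-1}^{10}}$, so the sum of these coefficients over all $i\geq0$ is at most~$p$. For the first assertion, apply~\eqref{step} as long as possible and finish with~\eqref{last}.

For the second, apply~\eqref{step} exactly~$i$ times, where $i\geq1$ is the largest integer with $s_0+\dots+s_{i-1}\leq\Delta$. By the first assertion, the remaining term is at most $e^{-r_{i-1}}$. As $\Delta<2s_i$, we have $r_{i-1}\geq\Delta^c$.
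\end{proof}

Let $\tau_k=T_{k+1}-T_k$. We bound the probability that $\tau_k>2^m$, for $m\geq0$. Put $r=(\theta+m)^4$. We define a $2r^{12}$-local event~$E_m$ and a number~$\eta_m$ such that
\begin{equation}\label{eta}
\Po_x[T_{x_1+1}>2^m]\leq\eta_m\qquad\text{if $x\in\I$ and $E_m(x)$ fails.}
\end{equation}
Let~$p_m$ be the sum of~$\eta_m$ and the bound that Lemma~\ref{l_sample} gives for~$E_m$. By the Markov property at~$T_k$, both assertions of that lemma hold for the event $\{\tau_k>2^m\}$, with~$p_m$ in place of~$p$.

\emph{The case $2^m<r^{50}$.} Here $2^m$ and~$r$ are at most~$\theta^C$. Take $E_m=\{e_1\in\V\}$ and $\eta_m=7/\beta$; then~\eqref{eta} holds by considering the first step. These values of~$m$ contribute at most $\theta^C(e^{-cu}+\beta^{-1})$ to $\sum_m2^mp_m$.

\emph{The case $2^m\geq r^{50}$.} Define $n\geq1$ by $r^{50}\beta^{n-1}\leq2^m<r^{50}\beta^n$, and let
\[
E_m=\RR(0,r)\cup\bigcup_{y\in\Lambda(0,r)}\TT_n^r(y).
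\]
If $E_m(x)$ fails, Lemma~\ref{l_exit}(b) bounds the mean exit time from $\Lambda(x,r)$ by $2^m/(4r)$, from any site. So the exit time exceeds~$2^m$ with probability at most~$2^{-r}$. With Lemma~\ref{l_exit}(a), this gives~\eqref{eta} for $\eta_m=2e^{-\sqrt r}$. By~\eqref{tail} and the assumption $\beta\leq\beta_c$,
\[
\bP[E_m]\leq e^{-r}+Cr^{37}(n+1)^{-cu}\beta^{-n}\leq e^{-r}+r^C(n+1)^{-cu}\,2^{-m}.
\]
The definition of~$n$ and the bound $\ln\beta\leq10u$ imply $m\leq C\theta n$. Hence
\[
2^mp_m\leq\theta^C(n+1)^{C-cu}+C2^me^{-(\theta+m)^2},
\]
and each~$n$ comes from at most $C\theta n$ values of~$m$.

The exponents~$C$ are absolute and~$u$ is large. Combining the two cases, we obtain
\begin{equation}\label{mu}
\mu:=1+\sum_{m\geq0}2^mp_m\leq1+\theta^C(e^{-cu}+\beta^{-1}),\qquad
2^mp_m\leq C_{u,\beta}(m+1)^{-4}.
\end{equation}

\begin{lemma}\label{l_lln}
We have $\limsup_NT_N/N\leq\mu$, $\IP$-a.s.
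\end{lemma}

\begin{proof}
Fix $\eps>0$. Let~$N$ be large and $\Delta=\lfloor N^{1/4}\rfloor$. We have $\tau_k\leq\tau_k'+\tau_k''$, where
\[
\tau_k'=1+\sum_{m:\,2^m\leq\Delta}2^m\one\{\tau_k>2^m\}\leq2\Delta,\qquad
\tau_k''=\sum_{m:\,2^m>\Delta}2^m\one\{\tau_k>2^m\}.
\]
By~\eqref{mu} and Markov's inequality, $\sum_{k<N}\tau_k''\leq\eps N$ except with probability $C_{u,\beta,\eps}(\ln N)^{-3}$. Also $\sum_{k<\Delta}\tau_k'\leq\eps N$.

For $k\geq\Delta$, let $M_k=\IE[\tau_k'\mid\FF_{k-\Delta}]$ and $F=\{M_k>\mu+\eps\}$. The events~$E_m$ with $2^m\leq\Delta$ are $(\ln N)^C$-local, so the second assertion of Lemma~\ref{l_sample} applies to them. It gives
\[
(\mu+\eps)\IP[F]\leq\IE[\tau_k';F]\leq\mu\IP[F]+2\Delta e^{-\Delta^c}.
\]
Thus $M_k\leq\mu+\eps$ for all $\Delta\leq k<N$, except with probability at most~$1/N$. The variables $\tau_k'-M_k$ are centred and bounded by~$2\Delta$, and they are uncorrelated when their indices differ by more than~$\Delta$. Their sum over $\Delta\leq k<N$ therefore has variance at most $CN^{7/4}$. By Chebyshev's inequality,
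\[
\IP[T_N>(\mu+4\eps)N]\leq C_{u,\beta,\eps}(\ln N)^{-3}.
\]
Apply the Borel--Cantelli lemma along $N=\lfloor(1+\eps)^i\rfloor$, use the monotonicity of~$T_N$, and let $\eps\to0$.
\end{proof}

We can now prove parts (i) and~(ii) of Theorem~\ref{t_main}. Let~$k$ be large and $r=\lceil\sqrt k\rceil$. Apply Lemma~\ref{l_sample} to $\RR(0,r)$, and then Lemma~\ref{l_exit}(a). The walk visits level $k-r$ between times $T_k$ and~$T_{k+1}$ with probability at most $2e^{-\sqrt r}$, which is summable in~$k$. So, a.s.\ for all large~$k$, we have $X_n\cdot e_1\geq k-\lceil\sqrt k\rceil$ whenever $T_k\leq n<T_{k+1}$. Lemma~\ref{l_lln} gives
\[
\liminf_{n\to\infty}\frac{X_n\cdot e_1}n\geq\frac1\mu>0 .
\]
If $\beta\geq\sqrt{\beta_c}$, then $\theta\leq u+2$ and $\beta^{-1}\leq e^{-cu}$. In that case~\eqref{mu} gives $\mu\leq1+e^{-cu}$, with a smaller~$c$. \qed

\subsection{The speed vanishes above the critical bias}

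We prove part~(iii). Let $\beta>\beta_c$ and fix a small $\eps>0$. For large~$n$, put $h=\lfloor\ln n/\ln\beta\rfloor+1$, so that $\beta^h>n$.

Suppose that $\DD(x)$ occurs, and let~$z$ be a top site of the trap. From~$x$, the walk goes straight to $y=x+\ell e_1$ with probability at least~$8^{-\ell}$. The entrance edge has conductance~$\beta^{y_1}$, and~$y$ is joined to~$z$ by at most $Ch^4$ edges of at least that conductance. So the walk then reaches~$z$ before $y-e_1$ with probability at least~$ch^{-4}$. From~$z$, it reaches $y-e_1$ before returning to~$z$ with probability at most $\beta^{y_1}/\pi(z)\leq\beta^{-h}<1/n$. It therefore stays in the trap for~$n$ more steps with probability at least~$1/4$. Altogether,
\[
\Po_x[T_{x_1+3h}>n]\geq e^{-3\eps h}\qquad\text{on }\DD(x).
\]

Let $a_i=\IP[T_{3hi}\leq n]$. For each site $x\in B(0,n)$ of level~$3hi$, apply Lemma~\ref{l_dig} to
\[
\phi=\one\{0\in\I\}\,\Po_0[T_{3hi}\leq n,\ X_{T_{3hi}}=x].
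\]
Summing over~$x$, we obtain
\[
a_i-a_{i+1}\geq p\,(a_i-\delta),\qquad\text{where }p=e^{-(\zeta+10\eps)h},\quad\delta=Cn^3e^{-c_{u,\eps}h^2}.
\]
Hence $a_i\leq\delta+e^{-pi}$. For $i=\lceil p^{-1}\ln^2n\rceil$ this bound is summable in~$n$. So, a.s.\ for all large~$n$,
\[
X_n\cdot e_1\leq n^{\alpha},\qquad\alpha=\frac{\zeta+11\eps}{\ln\beta}.
\]
This proves the stated bound, and $\alpha<1$ if~$\eps$ is small.

To control the other coordinates, we use the Carne--Varopoulos inequality~\cite[Theorem~13.4]{LP}:
\[
\Po_0[X_n=y]\leq2\sqrt{\pi(y)/\pi(0)}\;e^{-\|y\|^2/(2n)}.
\]
Sum it over the sites $y\in B(0,n)$ with $y_1\leq n^\alpha$ and $\|y\|\geq n^{(3+\alpha)/4}$. The result is at most $Cn^4\beta^{n^\alpha}\exp(-\frac12n^{(1+\alpha)/2})$, which is summable in~$n$. Hence $X_n/n\to0$ a.s. \qed

\end{document}
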